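\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Localisation for arbitrary disorder]{Localisation for arbitrary disorder: the hierarchical Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model with the dyadic hierarchical Laplacian has almost surely pure point spectrum for every single-site distribution, in every spectral dimension and at every strength of the disorder. This includes Bernoulli potentials, whereas earlier results required a density. The operator arises from a diagonal one by successive rank one perturbations, so its spectrum is governed by a secular function that obeys a scalar recursion. We show that this recursion makes any non-degenerate disorder effectively continuous, down to scales that are super-exponentially small in the number of steps.
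\end{abstract}

\maketitle

\section{Introduction}

Anderson localisation is not expected to depend on the regularity of the law of the random potential. Its proofs do. Most of them rest on \emph{spectral averaging} \cite{We,SW}, which is unavailable when the potential takes only two values. Such \emph{Bernoulli potentials} have required separate methods, see for instance \cite{CKM} in one dimension and \cite{BK,DS,LZ} near the spectral edge in higher dimensions.

The \emph{hierarchical Anderson model}, introduced by Bovier \cite{Bo}, is a standard testing ground because it has a tunable spectral dimension $d$ and an exact renormalisation map. Delocalised states at a special energy were conjectured for $d>4$ in \cite{Bo}, and reported numerically for $d>2$ in \cite{MLPS}. On the rigorous side, Molchanov \cite{Mo} proved pure point spectrum for Cauchy disorder. Kritchevski \cite{K1,K2} extended this to more general densities, assuming $d<4$ or a Cauchy component. The strongest result we know is due to von Soosten and Warzel \cite{vSW}. It gives pure point spectrum in every dimension for bounded densities with at most Cauchy tails, and dynamical localisation and Poisson statistics under a further hypothesis. All these proofs use absolute continuity, and to our knowledge the Bernoulli case has been open in every dimension. (The recent paper \cite{LSZ} concerns a different model, in which the kinetic term is the lattice Laplacian and the hierarchy lies in the potential.)

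Here we remove every assumption on the single-site law. We start from the idea that Bovier and Faggionato \cite{BF} used to analyse the REM-like trap model. A rank one perturbation of a diagonal matrix is solved by one scalar \emph{secular function}, an average of independent terms, and spectral quantities become integrals of expressions in that function. The hierarchical model has this structure at each level. In \cite{BF} the integration contour stays away from the spectrum, so the law of large numbers suffices. We need the law of the secular function on the spectrum itself, and at very high resolution.

The argument has two parts. Section \ref{s:model} states an anti-concentration estimate for the secular function and deduces localisation from it. Section \ref{s:sec} proves the estimate. Its central observation is that the recursion combines random fluctuations of sizes $2^{-t}$ and $2^{-t'}$ into one of size about $2^{-t-t'}$, in only $O(\log t)$ levels. Using non-linearity to produce smoothness is in the spirit of the expansion and sum-product arguments of \cite{Bg,BD}, although we need none of their results. The use of Sperner's theorem follows \cite{BK,AGKW}. A technical construction is deferred to the appendix.

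\section{The hierarchical Anderson model}\label{s:model}

A \emph{block of level $k$} is a subset $\{i2^k,\dots,(i+1)2^k-1\}$ of $\mathbb N_0$. For a block $B$ let $\varphi_B:=|B|^{-1/2}1_B$, and let $\Pi_k$ be the orthogonal projection of $\ell^2(\mathbb N_0)$ onto the span of the $\varphi_B$ of level $k$. Given $p>0$ and $0<\kappa<1$, we set
\begin{equation}
H:=V+\sum_{k\ge1}p_k\Pi_k,\qquad p_k:=p\kappa^k,
\end{equation}
where $V$ is multiplication by i.i.d.\ real random variables $V_y$. The spectral dimension is $d=2/\log(1/\kappa)$. All logarithms are to base $2$.

\begin{theorem}\label{t:main}
For every $p>0$, every $\kappa\in(0,1)$ and every law of $V_0$, the operator $H$ has almost surely pure point spectrum.
\end{theorem}

If $V_0$ is constant, the differences $\varphi_{B'}-\varphi_{B''}$, with $B',B''$ the two halves of a block, form a complete system of eigenvectors. From now on $V_0$ is not constant.

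For a block $B$ of level $k$, let $H_B:=V+\sum_{r\le k}p_r\Pi_r$, acting on $\ell^2(B)$, and
\[
g_B(z):=\langle\varphi_B,(H_B-z)^{-1}\varphi_B\rangle,\qquad h_B:=p_{k+1}g_B,\qquad \chi_B:=\sum_{r>k}p_r\Pi_r\varphi_B .
\]
Thus $g_B(z)=\sum_i w_i/(\lambda_i-z)$, with at most $2^k$ terms, $w_i>0$ and $\sum_iw_i=1$. We write $P_c$ for the projection onto the continuous subspace of $H$. The algebra of the model is contained in the next proposition, whose first part is the renormalisation map of \cite{vSW} in other coordinates.

\begin{prop}\label{p:alg}
{\rm(i)} If $B',B''$ are the halves of $B$, then
\begin{equation}\label{rec}
h_B=f(h_{B'}+h_{B''}),\qquad f(s):=\frac{\kappa s}{2+s}.
\end{equation}
{\rm(ii)} For $\xi\in\ell^2(B)$,
\[
P_c\xi=-F_\xi(H)P_c\chi_B,\qquad F_\xi(\lambda):=\langle\varphi_B,(H_B-\lambda)^{-1}\xi\rangle .
\]
\end{prop}

\begin{proof}
If $B$ has level $k+1$, then $H_B$ is the sum of $H_{B'}\oplus H_{B''}$ and the rank one operator $p_{k+1}\langle\varphi_B,\cdot\rangle\varphi_B$. The resolvent identity gives $g_B=a/(1+p_{k+1}a)$ with $a=(g_{B'}+g_{B''})/2$, which is (i). If $H_Be=\lambda_ie$, then $(H-\lambda_i)e=\langle\varphi_B,e\rangle\chi_B$. Since $H-\lambda_i$ is injective on the continuous subspace, $P_ce=\langle\varphi_B,e\rangle(H-\lambda_i)^{-1}P_c\chi_B$. Expanding $\xi$ in eigenvectors gives (ii).
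\end{proof}

The poles of $h_B$ are thus the roots of the secular equation $2+h_{B'}+h_{B''}=0$. At a real energy $E$ we regard $h_B(E)$ as a point of the circle $\bar\RR=\RR\cup\{\infty\}$, with arc length $dx/(1+x^2)$. All residues have the same sign, so \eqref{rec} remains valid if any sum involving $\infty$ is read as $\infty$. Let $m_k^E$ be the law of $h_B(E)$ for $B$ of level $k$. Our main estimate is the following.

\begin{prop}\label{p:smooth}
There is a countable set $\mathcal N$ such that every $E_0\in\RR\setminus\mathcal N$ has an open neighbourhood $U$ and constants $C,T_0$ with the following property. For all $E\in U$, all integers $T\ge T_0$ and $k\ge(\log T)^{13}$, and every arc $J$ of length $2^{-T}$,
\[
m_k^E(J)\le C^k\,2^{-T}.
\]
\end{prop}

\noindent{\bf Remark.} For a Bernoulli potential $m_k^E$ is purely atomic, so some restriction on $T$ is necessary. What matters is that $T$ may be any power of $k$, which makes the factor $C^k$ harmless. We make no claim about dynamical localisation or level statistics.

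\medskip
In the rest of this section we assume Proposition \ref{p:smooth}. We fix such a set $U$ and a compact interval $I\subset U$. The value of $C$ may change from line to line.

\subsection{Spectral averaging over a block}

Let $\mu_B$ be the spectral measure of $\varphi_B$ with respect to $H$.

\begin{lemma}\label{l:wegner}
Let $T,k$ be as in Proposition \ref{p:smooth} and $\ep=2^{-T}$. For $E\in I$ and $B$ of level $k$,
\[
\EE\bigl(\mu_B([E-\ep,E+\ep])\,\big|\,V_y,\ y\notin B\bigr)\le C^k\ep .
\]
\end{lemma}

\begin{proof}
Put $z=E+i\ep$. The block $B$ is coupled to its complement only through $\varphi_B$, so the Schur complement formula gives
\[
G:=\langle\varphi_B,(H-z)^{-1}\varphi_B\rangle=\frac1{1/g_B(z)+w}.
\]
Here $\Im w\le0$, and $w$ depends only on the potential outside $B$. The Schur formula for $H_B$ shows that $X(\zeta):=1/g_B(\zeta)+\zeta$ has $\Im X\le0$ in the upper half-plane. With $W:=w-z$, the function $\zeta\mapsto1/(X(\zeta)+W)$ is therefore holomorphic there and bounded by $1/\ep$. This yields the integral representation
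\[
\Im G=\frac1\pi\int\frac{\ep}{(\lambda-E)^2+\ep^2}\,\Im\frac1{X(\lambda)+W}\,d\lambda .
\]
For $\lambda\in U$, the variable $X(\lambda)=\lambda+p_{k+1}/h_B(\lambda)$ falls into a given interval of length $\ep$ with probability at most $C^k\ep$, because $x\mapsto1/x$ is an isometry of $\bar\RR$. It is independent of $W$, and $|\Im W|\ge\ep$. Hence $\Im(X(\lambda)+W)^{-1}$ has conditional expectation at most $C^k$. The region $\lambda\notin U$ contributes at most $C$. Finally, $\mu_B([E-\ep,E+\ep])\le2\ep\Im G$.
\end{proof}

\subsection{Absence of continuous spectrum}

Let $B_k$ be the block of level $k$ that contains $0$, and let $\tilde B_k:=B_{k+1}\setminus B_k$. Quantities attached to these blocks are written $h_k,\tilde h_k$, $\mu_k,\tilde\mu_k$, and so on. Both blocks have the same vector
\[
\chi_k=\sum_{r>k}p_r2^{-(r-k)/2}\varphi_r .
\]
Let $\tau_k$ be the spectral measure of $P_c\chi_k/p_{k+1}$. By Proposition \ref{p:alg}(ii), the spectral measures of $P_c\varphi_k$ and $P_c\tilde\varphi_k$ are $h_k^2\tau_k$ and $\tilde h_k^2\tau_k$.

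\begin{lemma}\label{l:comp}
Almost surely there is an $l\ge1$ such that $\tau_l\le2^{Ck^2}(\mu_k+\tilde\mu_k)$ on $I$ for all $k\ge l$.
\end{lemma}

\begin{proof}
Let $L_k=C_1^k$, with $C_1$ large. We claim that almost surely, for all large $k$,
\begin{equation}\label{nodouble}
\min(|h_k|,|\tilde h_k|)<L_k\quad\text{and}\quad\max(|h_k|,|\tilde h_k|)>1/L_k\qquad\text{on }I.
\end{equation}
The smallest point of $I$ at which the first inequality fails is the left end of $I$, or a solution of $|h_k|=L_k$ or of $|\tilde h_k|=L_k$. Each equation has at most $2^{k+1}$ solutions, and they are independent of the other block. By Proposition \ref{p:smooth}, failure has probability at most $C^k/L_k$, which is summable. The second inequality is treated in the same way, and the claim follows.

Put $s=h_k+\tilde h_k$. Since $\varphi_{k+1}=(\varphi_k+\tilde\varphi_k)/\sqrt2$, Proposition \ref{p:alg}(ii) gives $h_{k+1}^2\tau_{k+1}=\frac12s^2\tau_k$. These measures have no atoms, so \eqref{rec} implies
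\[
(1+h_{k+1}^2)\tau_{k+1}=\frac{(2+s)^2+\kappa^2s^2}{2\kappa^2}\,\tau_k\ge C^{-1}(1+s^2)\tau_k .
\]
Moreover $1+h_k^2\le2(1+s^2)(1+\min(h_k^2,\tilde h_k^2))$. By \eqref{nodouble}, for large $k$ we have on $I$
\[
(1+h_k^2)\tau_k\le CL_k^2(1+h_{k+1}^2)\tau_{k+1},\qquad
(1+h_k^2)\tau_k\le2L_k^2(\mu_k+\tilde\mu_k).
\]
Iterate the first bound from $l$ to $k$, and then apply the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\eta>0$ with $\kappa(1+3\eta)^2<1$, and define the resonant set
\[
R_n:=\{\lambda\in\RR:\ |\tilde h_n(\lambda)|>\eta\ \text{ or }\ \partial_\lambda\tilde g_n(\lambda)>(2/\kappa)^n\},
\]
poles included. It depends only on the potential in $\tilde B_n$ and has at most $C2^n$ connected components. By Boole's identity \cite{Boo}, $|\{|\tilde g_n|>t\}|=2/t$. Outside the intervals of radius $r=2^{-n}\kappa^{n/2}$ around the poles, $\partial_\lambda\tilde g_n$ has integral at most $2/r$. Together with Markov's inequality this gives $|R_n|\le C\kappa^{n/2}$.

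Cover $I$ by a grid of mesh $2^{-2n}$, and apply Lemma \ref{l:wegner}, with $T=2n$ and $k=\lceil n^{1/3}\rceil$, to the cells that meet $R_n$. For large $n$ we obtain
\[
\EE\,(\mu_k+\tilde\mu_k)(R_n\cap I)\le C^k(\kappa^{n/2}+2^{-n}).
\]
This remains summable in $n$ after multiplication by $2^{Ck^2}$. By Lemma \ref{l:comp}, almost surely $\sum_n\tau_l(R_n\cap I)<\infty$, so that $\tau_l(I\cap\limsup R_n)=0$. By Proposition \ref{p:alg}(ii), the spectral measure of $P_c\delta_0$ is absolutely continuous with respect to $\tau_l$. It therefore vanishes on $I\cap\limsup R_n$.

Now fix $n_0$, let $A:=I\setminus\bigcup_{n\ge n_0}R_n$ and $P:=1_A(H)P_c$, and put $a_n:=\sup_{r\ge n}\|P\varphi_r\|\le1$. Then $\|P\chi_n\|\le3p_{n+1}a_n$. For $n\ge n_0$, Proposition \ref{p:alg}(ii) gives $\|P\tilde\varphi_n\|\le3\eta a_n$, and hence
\[
a_{n+1}\le2^{-1/2}(1+3\eta)\,a_n .
\]
Since $\sum_{y\in\tilde B_n}|F_{\delta_y}|^2=\partial_\lambda\tilde g_n$, the same proposition gives
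\[
\sum_{y\in\tilde B_n}\|P\delta_y\|^2\le(2/\kappa)^n\|P\chi_n\|^2\le C_{n_0}\bigl(\kappa(1+3\eta)^2\bigr)^n .
\]
Thus $\Tr P<\infty$. The range of $P$ is a finite-dimensional invariant subspace that contains no eigenvector, so $P=0$.

We conclude that the spectral measure of $P_c\delta_0$ almost surely vanishes on $I$. Countably many such intervals cover $\RR\setminus\mathcal N$, and $\mathcal N$ is countable, so $P_c\delta_0=0$ almost surely. Bitwise addition of $y$ modulo $2$ permutes the blocks of each level and sends $y$ to $0$. Hence the same holds for every $\delta_y$.
\end{proof}

\section{The secular function at a fixed energy}\label{s:sec}

This section proves Proposition \ref{p:smooth}. We write $m_k$ for $m_k^E$. By \eqref{rec}, $m_{k+1}$ is the image of $m_k\otimes m_k$ under $(x,y)\mapsto f(x+y)$.

A \emph{component of level $k$} is a positive measure $\nu\le m_k$, and its \emph{weight} is its total mass. A \emph{mixture} of probability measures $\nu_\omega$ is a measure $\int\nu_\omega\,\pi(d\omega)$ with $\pi$ positive. For a M\"obius map $A$ with matrix in $SL_2(\RR)$, we write $\|A\|$ for the norm of that matrix. Then $A$ distorts arc length by a factor of at most $\|A\|^2$. For finite $y$, the map $f_y(x):=f(x+y)$ has $\|f_y\|\le C(1+|y|)$.

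For integers $t$ and $k$, we call $(t,k)$ \emph{available} if there is a component of level $k$ and weight at least $t^{-3}$ that is a mixture of measures $\frac12(\delta_x+\delta_y)$ with
\[
2^{-t-1}<\operatorname{dist}(x,y)\le2^{-t}.
\]
We first find one available pair with $t\gg k$. From it we generate all large $t$, up to a small error, and then conclude by Fourier analysis.

\subsection{A first small fluctuation}

\begin{lemma}\label{l:generic}
There is a countable set $\mathcal N$ such that, for $E_0\notin\mathcal N$, all $h_k(E_0)$ are almost surely finite, and two independent copies of $h_k(E_0)$ coincide with probability at most $2^{-k^2/5}$ when $k$ is large.
\end{lemma}

\begin{proof}
For $k\ge1$ the matrix $H_{B_k}$ has positive off-diagonal entries, so its top eigenvalue has a positive eigenvector. This eigenvalue is therefore the largest pole of $g_k$, and it is strictly increasing in each $V_y$. Let $\beta_k$ be the largest atom of its law. We generate $V$ by sampling two independent potentials and choosing between them at each site with a fair coin. If they differ at $n$ sites, a level set of the top eigenvalue is an antichain in $\{0,1\}^n$. By Sperner's theorem its conditional probability is at most $C(n+1)^{-1/2}$. Since $n$ is binomial with mean of order $2^k$, we get $\beta_k\le C2^{-k/2}$.

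Let $\alpha_k$ be the largest atom of the law of the \emph{rational function} $g_k$. The function $g_{k+1}$ determines $g_k+\tilde g_k$. The largest pole of this sum is the largest pole of one of the summands, and that summand determines the other. Hence $\alpha_{k+1}\le2\beta_k\alpha_k$, and $\alpha_k\le2^{-k^2/5}$ for large $k$.

For each realisation, at most $2^{k+2}$ energies are either poles of $g_k$, or points where $g_k$ and $\tilde g_k$ agree without being the same function. Only countably many energies can have this property with positive probability for some $k$. We let $\mathcal N$ be the set of these energies.
\end{proof}

\begin{lemma}\label{l:start}
Let $E_0\notin\mathcal N$.

{\rm(i)} There are $j_0\ge1$, $\ep_*>0$ and a neighbourhood of $E_0$ on which $m_{j_0}(J)\le\frac12$ for all intervals $J$ of length $\ep_*$.

{\rm(ii)} For every large $j$ there are $t_*\ge j^2/8+1$ and a neighbourhood of $E_0$ on which some $(t,j)$ with $|t-t_*|\le1$ is available.
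\end{lemma}

\begin{proof}
For each $j$, almost surely $h_j(E)\to h_j(E_0)$ as $E\to E_0$. Part (i) follows by choosing $j_0$ such that all atoms of $m^{E_0}_{j_0}$ are at most $\frac14$.

For (ii), divide $\bar\RR$ into $N=2^{\lfloor j^2/6\rfloor}$ equal arcs. Sample a potential $V$, and then sample $V^*$ from the same law conditioned on $h_j(E_0)$ lying in the same arc. The pair is exchangeable. For every $E$, it therefore represents $m_j^E$ as a mixture of measures $\frac12(\delta_{h_j(E)}+\delta_{h_j^*(E)})$. Treating separately the arcs of mass less than $1/2N$, we find
\[
\PP\bigl(h_j(E_0)=h_j^*(E_0)\bigr)\le\tfrac12+2N2^{-j^2/5}\le\tfrac34 .
\]
So for some $t_*\ge j^2/7$, the distance of the two values lies in $(2^{-t_*-1},2^{-t_*}]$ with probability at least $1/(4t_*^2)$. For $E$ near $E_0$, it lies in $(2^{-t_*-2},2^{-t_*+1}]$ with probability at least $1/(8t_*^2)$. One of these three dyadic ranges has enough weight.
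\end{proof}

From now on $E$ lies in the neighbourhood given by (i). Constants $C,c>0$ and $O(\cdot)$ depend only on $\kappa,j_0,\ep_*$, unless indicated otherwise. In particular, they do not depend on the level $j$ in (ii), which will be chosen later.

\subsection{Staying away from the pole}

If $y$ is very large, then $f(x+y)$ hardly depends on $x$, and fluctuations of $x$ are lost. The next two lemmas limit this effect. Put
\[
\delta:=\frac{1-\kappa}2,\qquad\gamma:=2\delta\,\frac{1-\kappa}{1+\kappa},\qquad\ep_k:=\ep_*(\kappa/2)^{k-j_0}.
\]
We may assume that $\ep_*\le\min(\gamma,\kappa)/10$.

\begin{lemma}\label{l:half}
For $k\ge j_0$, every interval in $(-\infty,-\delta]$ of length at most $\ep_k$ has $m_k$-mass at most $\frac12$.
\end{lemma}

\begin{proof}
We use induction on $k$. An interval in $(-\infty,-\delta]$ of length at most $\ep_{k+1}$ has as its preimage under $f$ an interval $J'\subset(-2,-2\delta-\gamma]$ of length at most $\ep_k$. We must show that $x+y\in J'$ with $m_k\otimes m_k$-probability at most $\frac12$. This is clear if all intervals of length $\ep_k$ have mass at most $\frac12$.

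Otherwise, some interval $J$ of that length has mass $a>\frac12$, and $J\subset(-\delta-\ep_k,\infty)$ by the induction hypothesis. Let $J^*:=J'-J$. Since $\gamma\ge10\ep_k$, the set $J^*$ is disjoint from $J$, and $J^*+J^*$ is disjoint from $J'$. If $x+y\in J'$ and one of the two points is in $J$, then the other is in $J^*$. With $a^*:=m_k(J^*)\le1-a$, the probability is thus at most
\[
2aa^*+(1-a)^2-(a^*)^2\le2a(1-a)\le\tfrac12 .\qedhere
\]
\end{proof}

Given $\theta\in(0,1)$ and a large constant $C_\theta\ge8$, we call $\Lambda$ \emph{admissible} at level $k$ if $\Lambda\ge C_\theta^k$ and $m_k(\Lambda/2<|x|\le2\Lambda)\le\theta/4$. For every $L\ge C_\theta^k$ there is an admissible number in $[L,4^{4/\theta}L]$.

\begin{lemma}\label{l:pole}
Let $k\ge j_0$, let $\Lambda$ be admissible at level $k$, and let $\Lambda'\ge C_\theta^{k+1}$. For a component $\rho$ of level $k$, put $u=\rho(|x|\le\Lambda)$ and $v=\rho(|x|>\Lambda)$. Then
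\[
(\rho\otimes\rho)\bigl(|f(x+y)|>\Lambda'\bigr)\le\tfrac12(u+v^2)+\theta .
\]
\end{lemma}

\begin{proof}
The event implies that $x,y$ are finite and $|x+y+2|\le4/\Lambda'$. If $C_\theta$ is large, there is an $r\in[4/\Lambda',\ep_k/2]$ with $m_k(r<|x+1|\le2r)\le\theta/4$. We discard the pairs with a coordinate in this set or in $\{\Lambda/2<|x|\le2\Lambda\}$. They have mass at most $\theta$. Three cases remain:
\begin{itemize}
\item both points lie within $r$ of $-1$;
\item both lie in $[-\Lambda,\Lambda]$, farther than $r$ from $-1$ and on opposite sides of it;
\item both lie outside $[-\Lambda,\Lambda]$ and have opposite signs.
\end{itemize}
By Lemma \ref{l:half}, $a:=\rho(|x+1|\le r)\le\frac12$. The three cases have total mass at most $a^2+\frac12(u-a)^2+\frac12v^2\le\frac12(u+v^2)$.
\end{proof}

Take $\theta=0.01$, fix admissible numbers $\Lambda_k=2^{O(k)}$, and put $b_k:=m_k(|x|>\Lambda_k)$. With $\rho=m_k$ the lemma gives
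\begin{equation}\label{bk}
b_{k+1}\le\tfrac12(1-b_k+b_k^2)+0.01\le0.51 .
\end{equation}
All levels below are larger than $j_0$.

The bound \eqref{bk} allows us to collect many small fluctuations in one block. To state this, we call a function $\Phi(\zeta_1,\dots,\zeta_n)$ \emph{$D$-regular} if it is holomorphic on the polydisc $\|\zeta\|_\infty<2^{-D}$, real at real points, and satisfies
\[
|\Phi-\Phi(0)|\le1,\qquad|\partial_i\Phi|\ge2^{-D}\quad(i=1,\dots,n)
\]
on that polydisc. By Cauchy's estimates, its derivatives of order one, two and three are at most $2^{O(D)}$ on the polydisc of half the radius.

\begin{prop}\label{p:assemble}
For $i=1,\dots,n$, let $\mathcal F_i$ be a family of probability measures on $[-r,r]$ with $0$ in their support. Suppose that a component of level $k_i\in[k_-,k_+]$ and weight at least $q$ is a mixture of measures $A_*\lambda$ with $\lambda\in\mathcal F_i$ and $\|A\|\le2^{O(k_+)}$. Put
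\[
K:=k_++C\log(2n/q),\qquad D:=CK(K-k_-),
\]
and assume that $r\le2^{-2D}$. Then some component of level at most $K$ and weight at least $c$ is a mixture of measures
\[
\Phi_*(\lambda_1\otimes\dots\otimes\lambda_n),\qquad\lambda_i\in\mathcal F_i,
\]
where $\Phi$ is $D$-regular and $|\Phi(0)|\le2^{O(K)}$.
\end{prop}

The proof is given in Appendix \ref{s:app}. An available pair $(t,k)$ is a permitted input, with $A$ a rotation of $\bar\RR$ and $\lambda=\frac12(\delta_0+\delta_e)$, where $|e|$ is of order $2^{-t}$.

\subsection{Reaching finer and finer scales}

\begin{prop}\label{p:scales}
There is a neighbourhood $U$ of $E_0$ such that, for all large $T$ and all $E\in U$, some $(t,k)$ with
\[
T-(\log T)^5\le t\le T,\qquad k\le C(\log T)^2
\]
is available.
\end{prop}

The proof rests on the following lemma, which shows that available scales can be added.

\begin{lemma}\label{l:add}
There is a constant $C_*$ with the following property. Let $(t,k)$ and $(t',k')$ be available, with $2\le t'\le t$, and put
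\[
K:=\max(k,k')+C_*\log t,\qquad D:=K\,(K-\min(k,k')).
\]
If $t'\ge C_*D$, then some $(t'',k'')$ with $k''\le K$ and $|t''-t-t'|\le t'/10$ is available.
\end{lemma}

\begin{proof}
The construction uses $O(\log t)$ levels. Its implied constants do not depend on $C_*$, which we take large compared with them.

\emph{Step 1.} We apply Proposition \ref{p:assemble} to the two given components. The result is a component $\nu$ of some level $l$ and weight at least $c$, carried by $[-2^{O(K)},2^{O(K)}]$. It is a mixture of laws of functions of two fair bits. Flipping the \emph{fine} bit changes the value by $2^{-t+O(D)}$, and flipping the \emph{coarse} bit changes it by $2^{-t'+O(D)}$.

We can arrange in addition that
\begin{equation}\label{safe}
|x+y+2|\ge2^{-O(K)}\qquad\text{for all }x,y\text{ in the support of }\nu .
\end{equation}
To see this, let $\ep=\kappa/(8\Lambda_{l+1})$. The measures in the mixture have diameter less than $\ep/4$. Hence a third of the weight consists of measures lying to the left of $-1-\ep/4$, or of measures lying to the right of $-1+\ep/4$, or of measures lying within $\ep$ of $-1$. In the first two cases we keep that part. In the third case we apply $f_y$, with $y$ drawn from that same part, which gives values of modulus at least $4\Lambda_{l+1}$. We then apply $f_{y'}$, with $y'$ drawn from $m_{l+1}$ restricted to $[-\Lambda_{l+1},\Lambda_{l+1}]$. The values now lie in $[2\kappa/3,2\kappa]$. By \eqref{bk} the weight is still bounded below, and the effect of each bit has changed by a factor $2^{O(K)}$.

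\emph{Step 2.} Draw $x,y,x',y'$ independently from $\nu$ and form
\[
f\bigl(f(x+y)+f(x'+y')\bigr).
\]
This gives a component two levels higher, of weight at least $c$. Freeze everything except the fine bit of $x$ and the coarse bits of $y$ and $y'$. The component becomes a mixture of laws of $f(a+S)$, where
\[
S=f(s+\sigma e_0+\tau_1e_1)-f(s)+\tau_2e_2
\]
and $\sigma,\tau_1,\tau_2$ are independent fair bits. By \eqref{safe}, the numbers $|a|$, $|s|$ and $|s+2|^{-1}$ are at most $2^{O(K)}$. Moreover,
\[
|e_0|=2^{-t+O(D)},\qquad|e_1|,|e_2|=2^{-t'+O(D)} .
\]

Apply Proposition \ref{p:assemble} to $M:=3t+3$ copies of this component. We obtain a component of weight at least $c$ that is a mixture of laws of $G(\zeta)$, where
\[
G(\zeta):=\Phi\Bigl(\bigl(f(s_i+\zeta_{i,0}+\zeta_{i,1})-f(s_i)+\zeta_{i,2}\bigr)_{i\le M}\Bigr)
\]
is evaluated at $\zeta_{i,0}=\sigma_ie_{i,0}$ and $\zeta_{i,a}=\tau_{i,a}e_{i,a}$ for $a=1,2$. On a polydisc of radius $2^{-O(D)}$, the function $G$ is holomorphic, differs from $G(0)$ by at most $1$, and satisfies
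\begin{equation}\label{ratio}
\partial_{i,1}G=f'(s_i+\zeta_{i,0}+\zeta_{i,1})\,\partial_{i,2}G,\qquad|\partial_{i,2}G|\ge2^{-O(D)} .
\end{equation}

\emph{Step 3.} Fix $G$ and the coarse bits $\tau$. The $2^M$ choices of $\sigma$ give values in an interval of length $2$. Cut this interval into $2^M/4$ cells of length $2^{-3t}$. Then at least three quarters of the choices can be matched in disjoint pairs $\sigma\ne\hat\sigma$ whose values lie in the same cell.

Let $\zeta,\hat\zeta$ be the points corresponding to such a pair, and choose $i$ with $\sigma_i\ne\hat\sigma_i$. Since $f''(s)=-4\kappa/(2+s)^3$, the factors $f'$ in \eqref{ratio} at $\zeta$ and $\hat\zeta$ differ by at least $2^{-t-O(D)}$. Consequently, for $a=1$ or for $a=2$,
\[
|\partial_{i,a}G(\zeta)-\partial_{i,a}G(\hat\zeta)|\ge2^{-t-O(D)} .
\]
Let $\mathbf u$ be the unit vector in the direction $(i,a)$, and put
\[
\Gamma(x):=G(\zeta+x\mathbf u)-G(\hat\zeta+x\mathbf u).
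\]
Then $|\Gamma(0)|\le2^{-3t}$ and $|\Gamma'(0)|\ge2^{-t-O(D)}$. Since $\|\zeta-\hat\zeta\|_1\le2^{-t+O(D)}$, Cauchy's estimates give $|\Gamma'|,|\Gamma''|\le2^{-t+O(D)}$ for $|x|\le|e_{i,a}|$. Flipping $\tau_{i,a}$ in both members of the pair corresponds to $x=\pm e_{i,a}$. As $t\ge t'\ge C_*D$, Taylor's formula shows that the new values differ by
\[
|\Gamma(\pm e_{i,a})|=2^{-t-t'+O(D)} .
\]
Their distance in $\bar\RR$ is of the same form.

For each $G$, some $(i,a)$ works for a fraction at least $1/2M$ of all matched pairs. Flipping this one bit is a bijection, so the new pairs are again disjoint. Finally, we select one of the $O(D)$ possible dyadic ranges $(2^{-t''-1},2^{-t''}]$ for the distance. The remaining weight is at least $c/(MD)\ge(t'')^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:scales}]
Start from the pair $(t_0,j)$ of Lemma \ref{l:start}(ii), so that $t_0\ge j^2/8$. Apply Lemma \ref{l:add} repeatedly, each time with two equal inputs. This gives available pairs $(t_i,k_i)$ with
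\[
1.9\le t_{i+1}/t_i\le2.1,\qquad k_i\le j+C(\log t_i)^2 .
\]
The hypothesis of the lemma holds at each step if $j$ is large, because
\[
D\le C\bigl(\sqrt{t_i}+(\log t_i)^2\bigr)\log t_i .
\]
We fix such a $j$, and let $U$ be the intersection of the two neighbourhoods in Lemma \ref{l:start}.

Given a large $T$, let $t$ be the largest $t_i\le T$. As long as $R:=T-t$ exceeds $(\log T)^5$, let $t'$ be the largest $t_i\le R/2$, and replace $t$ by the number $t''$ of Lemma \ref{l:add}. Here $R/5\le t'\le t$. Each step leaves $R$ positive and reduces it by a fixed factor, so there are $O(\log T)$ steps. All levels are therefore $O((\log T)^2)$. Hence $D=O((\log T)^4)$, which justifies each application of the lemma.
\end{proof}

\subsection{From fluctuations to a Lipschitz bound}

Fix a large $T$ and $E\in U$. Write $\ell:=\log T$ and
\[
Q(\nu):=2^T\sup\{\nu(J):\ J\text{ an arc of length }2^{-T}\}.
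\]
Note that $Q(A_*\nu)\le2\|A\|^2Q(\nu)$. We first construct a component on which $Q$ is controlled, and then increase its weight.

\begin{lemma}\label{l:fourier}
There is a component $\nu$ of level $O(\ell^5)$ and weight at least $c$ with $Q(\nu)\le2^{O(\ell^{12})}$.
\end{lemma}

\begin{proof}
For each integer $u\in[\ell^{11},2T]$, take the available pair given by Proposition \ref{p:scales} with $u$ in place of $T$. Apply Proposition \ref{p:assemble} to all these pairs, so that $K=O(\ell^2)$ and $D=O(\ell^4)$. We obtain a mixture of laws of $\Psi((\sigma_ue_u)_u)$, with independent fair bits $\sigma_u$, such that
\[
2^{-u-g/4}\le|e_u\partial_u\Psi(0)|\le2^{-u+g/4}.
\]
Here $g$ is a fixed multiple of $4$, of order $\ell^5$.

Next apply Proposition \ref{p:assemble} to $N:=2^{3g}$ copies of this component, with $A$ the translation by $\Psi(0)$. Now $K=O(\ell^5)$ and $D=O(\ell^{10})$. The result is a mixture of laws of
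\[
G=\Phi\bigl((\Psi_i-\Psi_i(0))_{i\le N}\bigr).
\]
The function $G$ has $2^{O(\ell^5)}$ variables, each of which is displaced by at most $2^{-\ell^{11}+O(\ell^5)}$. Its first derivatives are at least $2^{-O(\ell^{10})}$, and its second derivatives are at most $2^{O(\ell^{10})}$. So at all points considered, each first derivative is within a factor $2$ of its value at $0$.

Let $2^{\ell^{12}}\le|\xi|\le2^T$. In the $i$-th copy, select the bit with index
\[
u_i:=\lceil\log|\xi\,\partial_i\Phi(0)|\rceil+g/2\in[\ell^{11},2T],
\]
and condition on all bits that are not selected. The selected displacements are at most $2^{O(\ell^{10})}/|\xi|$. By Taylor's formula,
\[
\Bigl|G-G_0-\sum_{i\le N}\sigma_{i,u_i}a_i\Bigr|\le2^{O(\ell^{10})}\xi^{-2},\qquad2^{-g}\le|\xi a_i|\le1,
\]
where $G_0$ and the $a_i$ do not depend on the selected bits. Therefore
\[
|\EE e^{i\xi G}|\le\exp(-N2^{-2g}/8)+2^{O(\ell^{10})}|\xi|^{-1}\le2^{O(\ell^{10})}|\xi|^{-1}.
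\]
Esseen's inequality \cite{Es} states that, for any real random variable $G$,
\[
\sup_x\PP(|G-x|\le\ep)\le C\ep\int_{|\xi|\le1/\ep}|\EE e^{i\xi G}|\,d\xi .
\]
With $\ep=2^{-T}$, the right hand side is at most $2^{-T+O(\ell^{12})}$. Since $|G|\le2^{O(\ell^5)}$, the same bound holds for arcs of length $2^{-T}$. It is preserved under mixtures.
\end{proof}

\begin{lemma}\label{l:99}
In Lemma \ref{l:fourier}, the weight can be taken to be at least $0.99$.
\end{lemma}

\begin{proof}
Let $\nu_0$ be the component of Lemma \ref{l:fourier}, and $k$ its level. Let $\theta\le0.01$ be a small constant, to be chosen below. We construct components $\nu_n$ of level $k+n$ and weight $s_n$, and $\theta$-admissible numbers $L_n\ge\Lambda_{k+n}$ with $\nu_n(|x|>L_n/2)\le\theta$. Put
\[
\rho_n:=m_{k+n}-\nu_n,\qquad u_n:=\rho_n(|x|\le L_n),\qquad v_n:=\rho_n(|x|>L_n).
\]
By \eqref{bk}, $v_n\le0.51$. Let $\nu_n^+$ be the image under $(x,y)\mapsto f(x+y)$ of
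\[
\nu_n\otimes m_{k+n}|_{[-L_n,L_n]}+\rho_n|_{[-L_n,L_n]}\otimes\nu_n .
\]
This is a component with $Q(\nu_n^+)\le CL_n^2Q(\nu_n)$, and its weight is at least
\[
s_{n+1}:=s_n(1+u_n-v_n-\theta).
\]
Let $\nu_{n+1}$ be the multiple of $\nu_n^+$ with weight $s_{n+1}$, and choose $L_{n+1}$ such that $\nu_n^+(|x|>L_{n+1}/2)\le\theta$. For fixed $\theta$ and bounded $n$, these choices can be made with $L_n$ and $Q(\nu_n)$ at most $2^{O(\ell^{12})}$.

There are three contributions to $v_{n+1}$. The part $\nu_n^+-\nu_{n+1}$ contributes at most $\theta$. The unused pairs with a coordinate from $\nu_n$ contribute at most $2\theta$, since that coordinate must then exceed $L_n/2$ in modulus. The pairs from $\rho_n\otimes\rho_n$ are bounded by Lemma \ref{l:pole}. Hence $2v_{n+1}\le u_n+v_n^2+8\theta$. Using $s_n+u_n+v_n=1$, we get
\begin{equation}\label{convex}
s_{n+2}\ge s_{n+1}s_n+(1-s_{n+1})s_{n+1}+s_{n+1}v_n(1-v_n)-9\theta .
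\end{equation}
The first two terms form a convex combination of $s_n$ and $s_{n+1}$.

Put $\underline s_n:=\min(s_n,s_{n+1})$, so that $\underline s_0\ge c/3$. Suppose that $\underline s_n\ge c/3$ and that $s_n,s_{n+1},s_{n+2}\le0.99$. Then
\[
|s_{n+1}-s_n|+v_n\ge\tfrac12s_n(u_n+v_n)-\theta\ge c/600-\theta .
\]
So \eqref{convex} gives $s_{n+2}\ge\underline s_n+c_1-10\theta$, with $c_1>0$ independent of $\theta$. A second application of \eqref{convex} gives $\underline s_{n+2}\ge\underline s_n+c_1/200$, provided $\theta$ is small. Therefore $s_n$ exceeds $0.99$ after a bounded number of steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
Say that $x$ \emph{controls} $y$ if $|y|\le\max(8,2|x|)$. For finite $y$, the points that control $y$ form an arc. On this arc, the derivative of $f_y$ with respect to arc length is at least
\[
c\,\frac{1+x^2}{1+(x+y)^2}\ge c' .
\]
The point $y=\infty$ is controlled only by $x=\infty$.

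Given a decomposition $m_k=\nu+\rho$, let $\nu'$ be the image under $(x,y)\mapsto f(x+y)$ of the pairs in which a coordinate drawn from $\nu$ controls the other one. The preceding bound shows that $Q(\nu')\le CQ(\nu)$. Every pair from $\nu\otimes\nu$ is included. If a pair from $\nu\otimes\rho$ is not included, then $|y|>8$ and $|x+y|>4$, so that $|f(x+y)|\le2$. Writing $\rho':=m_{k+1}-\nu'$, and $|\cdot|$ for the weight, we find
\[
|\rho'|\le|\rho|^2+2\rho(|y|>8),\qquad\rho'(|y|>8)\le|\rho|^2 .
\]

We iterate this step, starting from the component of Lemma \ref{l:99}. The weights $r_n$ of the remainders satisfy
\[
r_0\le0.01,\qquad r_1\le0.03,\qquad r_{n+2}\le r_{n+1}^2+2r_n^2 .
\]
Thus $3\max(r_n,r_{n+1})$ is squared, or better, every two steps, and $r_n\le2^{-T}$ for all $n\ge C\ell$. For large $T$ and $k\ge\ell^{13}$, we conclude that
\[
Q(m_k)\le2^{O(\ell^{12})}C^k+1\le C_1^k .
\]
All constants are uniform in $E\in U$.
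\end{proof}

\appendix

\section{Assembling fluctuations}\label{s:app}

This appendix proves Proposition \ref{p:assemble}. We call a level $l$ \emph{good} if $b_l\le0.45$. By \eqref{bk}, at least one of any two consecutive levels is good.

\begin{lemma}\label{l:transport}
Let $\nu$ be a component of level $k$ and weight at least $q$, and let $l\ge k+C\log(2/q)$ be good. Suppose that $\nu$ is a mixture of measures $\nu_\omega$, each carried by an arc of length $2^{-Cl(l-k)}$. Then some component of level $l+1$ and weight at least $c$ is a mixture of measures $A_*\nu_\omega$, where $\|A\|\le2^{O(l(l-k))}$ and $A_*\nu_\omega$ is carried by $[-2^{O(l)},2^{O(l)}]$.
\end{lemma}

\begin{proof}
Since $m_k\otimes m_k\ge\nu\otimes m_k+(m_k-\nu)\otimes\nu$, the measure
\[
\int_{|y|\le\Lambda_k}(f_y)_*\nu\ (2m_k-\nu)(dy)
\]
is a component of level $k+1$. We iterate this operation. Before each step we scale the measure down, if necessary, to weight $0.01$. One step multiplies the weight by at least $1.99-2b_k\ge0.97$. By \eqref{bk}, two steps multiply it by at least
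\[
(1.99-2b_k)(0.97+b_k-b_k^2)\ge1.1 ,
\]
unless scaling intervenes. At level $l$ we therefore have weight at least $1/200$, and the maps used have norm $2^{O(l(l-k))}$.

Choose a point $x_0$ in the support of each transported measure, and sort the measures into four classes:
\[
|x_0|>2\Lambda_l,\qquad-\tfrac32\le x_0\le-\tfrac12,\qquad-2\Lambda_l\le x_0<-\tfrac32,\qquad-\tfrac12<x_0\le2\Lambda_l .
\]
Keep a class with at least a quarter of the weight, and apply one more map $f_y$. In the first two classes, draw $y$ from $m_l$ restricted to the set where $|y|\le\Lambda_l$ and $|x_0+y+2|>\ep_l/2$. This set has mass at least $0.05$, by Lemma \ref{l:half} and because $l$ is good. In the last two classes, draw $y$ from the class itself.

The supports are very short. In all cases we thus have $|y|\le3\Lambda_l$, and $|x+y+2|\ge\ep_l/4$ on the support. Hence $|f_y(x)|\le2^{O(l)}$.
\end{proof}

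\begin{lemma}\label{l:reg}
Let $\Phi$ be $D$-regular and $L\ge1$. If $\|A\|$, $|\Phi(0)|$ and $|A(\Phi(0))|$ are at most $2^L$, then $A\circ\Phi$ is $(D+O(L))$-regular.
\end{lemma}

\begin{proof}
Write $A(x)=(a_1x+a_2)/(a_3x+a_4)$, with determinant one, and let $x_0=\Phi(0)$. The vector $(a_1x_0+a_2,\,a_3x_0+a_4)$ has length between $2^{-L}$ and $2^{2L+1}$. Since $|A(x_0)|\le2^L$, it follows that
\[
2^{-2L-1}\le|a_3x_0+a_4|\le2^{2L+1}.
\]
On the disc $|x-x_0|\le2^{-5L-5}$ we therefore have $2^{-4L-4}\le|A'|\le2^{4L+4}$ and $|A-A(x_0)|\le1$. By the Schwarz lemma, $\Phi$ maps the polydisc of radius $2^{-D-5L-5}$ into this disc.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:assemble}]
Use Lemma \ref{l:transport} to bring all $n$ components to a common level $k_++O(\log(2/q))$. By Lemma \ref{l:reg}, applied to the identity function, each becomes a mixture of images of measures in $\mathcal F_i$ under $O(K(K-k_-))$-regular functions with values of size $2^{O(K)}$.

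Now group the components in twos, carrying an odd one along. Two components described by functions $\Phi_1$ and $\Phi_2$ of disjoint sets of variables give a component of the next level. It has weight at least $c^2$ and is described by $f\circ(\Phi_1+\Phi_2)$. If $\Phi_1$ and $\Phi_2$ are $D'$-regular, their sum is $(D'+1)$-regular. Another application of Lemma \ref{l:transport} uses $O(1)$ levels and restores both the weight $c$ and the bound $2^{O(K)}$ on the values. By Lemma \ref{l:reg}, the regularity parameter grows by $O(K)$.

After $\lceil\log n\rceil$ such rounds, one component remains. It has level at most $K$ and regularity parameter at most $D$, if the constants in their definitions are large enough. The assumption $r\le2^{-2D}$ and the Schwarz lemma ensure that, at every stage, the supports are as short as Lemma \ref{l:transport} requires.
\end{proof}

\end{document}
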